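# Prescribed digits in several bases at the conjectured threshold, and central binomial coefficients almost coprime to 105

Claude

*Autonomous unpublished manuscript*

**Abstract.** Croot, Mousavi and Schmidt predicted that if a finite set of odd primes satisfies Pomerance's heuristic condition, then for infinitely many $n$ each of these primes divides $\binom{2n}{n}$ only $o(\log n)$ times. For three primes this was known when all of them exceed $10^{94}$. We prove the prediction in full, in particular for $3,5,7$, and we obtain the sharp counting exponent. The same method determines the Hausdorff dimension of the set of real numbers that are simultaneously generic for given ergodic measures in pairwise multiplicatively independent bases.

## 1. Introduction

### The problem and previous results

Graham conjectured that $\binom{2n}{n}$ is coprime to $105$ for infinitely many $n$. An odd prime $p$ does not divide $\binom{2n}{n}$ exactly when all base-$p$ digits of $n$ are less than $p/2$. For distinct odd primes $p_0,\dots,p_r$, put
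$$s=1-\sum_{i=0}^r\frac{\log\big(2p_i/(p_i+1)\big)}{\log p_i}.\tag{1}$$
When $s>0$, Pomerance's heuristic [Po] predicts about $X^s$ integers $n\le X$ with $\binom{2n}{n}$ coprime to $p_0\cdots p_r$. For $3,5,7$ we have $s=0.02595\ldots$.

Croot, Mousavi and Schmidt [CMS, §1] formulated a low-multiplicity version. If $s>0$, there should be infinitely many $n$ with $v_{p_i}\binom{2n}{n}=o(\log n)$ for all $i$, where $v_p$ is the $p$-adic valuation. The following was known.

* Erdős, Graham, Ruzsa and Straus [EGRS] proved that for any two odd primes, $\binom{2n}{n}$ is infinitely often coprime to both.
* Croot, Mousavi and Schmidt [CMS] obtained multiplicities at most $\varepsilon\log n$ when the primes are sufficiently large in terms of $r$ and $\varepsilon$.
* Bloom and Croot [BC] removed the dependence on $\varepsilon$. They consider $k$ pairwise multiplicatively independent bases $g_j$ with $\sum_j\log_{g_j}(320k^5/\kappa_j)<1/(2k)$. They find $\gg_\varepsilon\log X$ integers $n\le X$ with all but $\varepsilon\log n$ of their base-$g_j$ digits below $\kappa_jg_j$. For three primes this applies when all exceed $10^{94}$. They remark that a threshold below $100$ probably requires new ideas.
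* Upper bounds of the expected size for intersections of invariant sets are due to Shmerkin [Sh] and Wu [Wu] for two bases, and to Corso and Shmerkin [CS] for any number of bases.

### New results

**Theorem 1.** Let $r\ge1$, and let $p_0,\dots,p_r$ be distinct odd primes with $s>0$ in (1). For every $\varepsilon>0$ and all large $X$, at least $X^s$ integers $n\le X$ satisfy
$$p_0\nmid\binom{2n}{n},\qquad v_{p_i}\binom{2n}{n}\le\varepsilon\log n\quad(1\le i\le r).$$
The exponent is sharp: for every $\delta>0$ there is $\varepsilon>0$ such that, for large $X$, at most $X^{s+\delta}$ integers $n\le X$ do so.

This proves the prediction of [CMS], and it covers every triple of odd primes. For example, along an infinite sequence of $n$, the number $\binom{2n}{n}$ is coprime to $3$, and its largest divisor of the form $5^a7^b$ is $n^{o(1)}$.

Call a list of integers $\ge2$ *independent* if $\log b/\log b'$ is irrational for any two entries $b,b'$.

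**Theorem 2.** Let $r\ge1$, let $b_0,\dots,b_r$ be independent, and let $\emptyset\ne D_i\subsetneq\{0,\dots,b_i-1\}$. Suppose that
$$s=1-\sum_{i=0}^r\Big(1-\frac{\log|D_i|}{\log b_i}\Big)>0.$$
For every $\varepsilon>0$ and all large $X$, at least $X^s$ integers $n\le X$ have all their base-$b_0$ digits in $D_0$ and, for each $i\ge1$, all but at most $\varepsilon\log n$ of their base-$b_i$ digits in $D_i$. The exponent is sharp in the sense of Theorem 1.

For initial segments $D_i$, the condition $s>0$ is exactly the threshold in [BC, Conjecture 1].

Write $\mathbb T=\mathbb R/\mathbb Z$ and $\mathcal E^b_m(y)=\frac1m\sum_{0\le j<m}\delta_{b^jy}$ for $y\in\mathbb T$. The point $y$ is *generic* for $\mu$ in base $b$ if $\mathcal E_m^b(y)\to\mu$ weakly.

**Theorem 3.** Let $b_1,b_2,\dots$ be a finite or infinite independent list. Let $\mu_i$ be an ergodic $\times b_i$-invariant probability measure on $\mathbb T$, and put $d_i=h(\mu_i)/\log b_i$, where $h$ is entropy. The set of points that are generic for $\mu_i$ in base $b_i$ for every $i$ has Hausdorff and packing dimension
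$$\max\Big\{0,\ 1-\sum_i(1-d_i)\Big\}.$$

Here the empty set has dimension $0$. For one base the theorem is classical [Eg, Bo]. When all the measures but one are Lebesgue measure, it follows from Host's theorem in the form given in [HS]. I know of no earlier proof of the general lower bound, even for two bases. Taking Bernoulli measures, we see that digit frequencies can be prescribed in all the bases at once whenever $\sum(1-d_i)<1$.

Graham's conjecture itself, which permits no exceptional digits, is not proved here.

All three lower bounds follow from one statement, which holds on *every* line. Let
$$W(\mu,\nu)=\sup\Big\{\int f\,d\mu-\int f\,d\nu:\ f\text{ is 1-Lipschitz on }\mathbb T\Big\}.$$
This metric induces weak convergence, is convex in each variable, and is at most $1/2$. Given bases $b_1,\dots,b_r$ and measures $\mu_1,\dots,\mu_r$, put
$$\Lambda=\prod_{i=1}^r(1/b_i,1],\qquad \ell_i(R)=\lceil\log_{b_i}R\rceil,\qquad \Delta_R(y)=\max_iW\big(\mathcal E^{b_i}_{\ell_i(R)}(y_i),\mu_i\big)\quad(y\in\mathbb T^r).$$
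Given $D_0$ and $R=b_0^L$, let $\mathcal D(R)$ be the set of integers $0\le a<R$ whose $L$ base-$b_0$ digits, including leading zeros, lie in $D_0$.

**Theorem 4.** Let $b_0,\dots,b_r$ be independent. Let $D_0\subseteq\{0,\dots,b_0-1\}$ be nonempty, and put $d_0=\log|D_0|/\log b_0$. For $1\le i\le r$ let $\mu_i,d_i$ be as in Theorem 3. Suppose that $s=1-\sum_{i=0}^r(1-d_i)>0$. Then for every $\varepsilon>0$ and every sufficiently large power $R$ of $b_0$,
$$\#\{a\in\mathcal D(R):\Delta_R(t+\lambda a/R)\le\varepsilon\}\ge R^{s-\varepsilon}\qquad\text{for all }\lambda\in\Lambda,\ t\in\mathbb T^r.$$

### Method

The starting point is an idea of Kim, Liao, Rams and Wang [KLRW, Lemmas 3.2 and 3.5]. They build a number block by block, and spend a vanishing proportion of the digits of each block on a correction that steers a Birkhoff sum to its target. Such corrections cost no dimension.

We use sparse corrections to steer one block to its targets in several bases at once. This succeeds for most states left by the earlier blocks (Lemma 13). The difficulty is that the construction might keep returning to the exceptional states. An entropy inequality (Proposition 8) rules this out, provided that we choose randomly among at least four options at each step.

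Choosing blocks from the most significant digit downwards follows [EGRS, CMS, BC]. The use of exponential curves to avoid Schanuel's conjecture in Lemma 7 comes from [CMS]. Lemma 5 is in the spirit of [LMP, Ho], and Lemma 6 is related to the entropic Balog–Szemerédi–Gowers argument [Ta]. Lemma 13 uses the blowing-up principle of [AGK].

## 2. Standard tools

We write $H$ for Shannon entropy, $I$ for mutual information, and $\|\cdot\|$ for the distance to the nearest integer. The torus $\mathbb T^r$ carries the maximum metric. Besides textbook facts about entropy, ergodic theory and dimension, we use four classical inequalities.

* **Kolmogorov–Rogozin [Ro].** Suppose that each of $k$ independent real random variables gives probability at most $1/2$ to every closed interval of length $L$. Then their sum gives probability at most $C/\sqrt k$ to every such interval, with $C$ absolute.
* **Hoeffding's lemma (see [Mc]).** A centred random variable $\zeta$ with values in an interval of length $L$ satisfies $\mathbb Ee^{h\zeta}\le e^{h^2L^2/8}$ for all real $h$.
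* **McDiarmid [Mc].** Let $f$ be a function of $m$ independent variables that changes by at most $1$ when one variable changes. Then $\mathbb P(f\le\mathbb Ef-u)\le e^{-2u^2/m}$ for $u\ge0$.
* **Turán–Nazarov [Na].** Given real $u_0,\dots,u_r$, there is $C$ such that $\sup_{[0,1]}|f|\le C|E|^{-r}\sup_E|f|$ for every $f(\tau)=\sum_{i=0}^rc_ie^{u_i\tau}$ and every $E\subset[0,1]$ of positive measure.

## 3. Three lemmas

Fix an integer $Q\ge2$. Let $a_1,a_2,\dots$ be random digits in $\{0,\dots,Q-1\}$, not necessarily independent. Call level $j$ *spread* if
$$\mathbb P(a_j=a\mid a_1,\dots,a_{j-1})\le1/4\quad\text{almost surely, for every }a.$$

**Lemma 5.** For every $\varepsilon\in(0,1)$ there is $k=k(Q,\varepsilon)$ with the following property. If at least $G$ of the levels $1,\dots,N$ are spread, then the sum of $k$ independent copies of $\sum_{j\le N}a_jQ^{-j}$ takes each value with probability at most $Q^{-(1-\varepsilon)G}$.

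*Proof.* Let $h$ be a large integer, and put $m=h^2$ and $k=Q^{2m}$. Put $a_j=0$ for $j>N$. Choose greedily $p\ge G/m$ spread levels $\tau_1+1<\dots<\tau_p+1\le N$ with gaps at least $m$, and put $\tau_{p+1}=N+m$.

Let $S$ be the sum of the $k$ copies, and let $\mathcal F_l$ be generated by the first $\tau_l$ digits of all the copies. Put $S_l=\mathbb E[S\mid\mathcal F_l]$ and $\rho_l=Q^{m-\tau_l}$. We claim that for every real $y$ and $l\le p$,
$$\mathbb E\big[e^{-|y-S_{l+1}|/\rho_{l+1}}\mid\mathcal F_l\big]\le Q^{-(1-\varepsilon)m}e^{-|y-S_l|/\rho_l}.\tag{2}$$
Since $S_{p+1}=S$, iterating (2) gives $\mathbb P(S=y)\le Q^{-(1-\varepsilon)mp}$, which proves the lemma.

To prove (2), condition on $\mathcal F_l$. Put $\zeta=(S_{l+1}-S_l)/\rho_l$ and $v=(y-S_l)/\rho_l$. Then $\zeta$ is a sum of $k$ independent centred variables. Each is a constant plus $Q^{-m-1}(a+\vartheta)$, where $a$ is the digit of that copy at level $\tau_l+1$ and $\vartheta$ is a random variable in $[0,1)$.

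Each summand lies in an interval of length $Q^{-m}$. Hoeffding's lemma therefore gives $\mathbb Ee^{h|\zeta|}\le2e^{h^2/8}$.

A closed interval of length $Q^{-m-1}$ is compatible with at most two values of $a$, so each summand gives it probability at most $1/2$. By Kolmogorov–Rogozin, $\zeta$ gives each interval of length $Q^{-m}$ probability $O(Q^{1-m})$. Summing over such intervals yields $\mathbb Ee^{-Q^m|v-\zeta|/2}\le CQ^{1-m}$, with $C$ absolute.

Since $\rho_l/\rho_{l+1}\ge Q^m\ge Q^m/2+1$, Hölder's inequality bounds the left side of (2) by
$$e^{-|v|}\,\mathbb E\big[e^{-Q^m|v-\zeta|/2}e^{|\zeta|}\big]\le e^{-|v|}(CQ^{1-m})^{1-1/h}\,2e^{h/8}=e^{-|v|}Q^{-m+O(h)}.$$
This gives (2) for large $h$. ∎

**Lemma 6.** Let $U,A$ be finitely valued random variables, with $U$ in an abelian group. Let $\phi$ map the values of $A$ to that group, and put $V=U+\phi(A)$. Suppose that the sum of $k$ independent copies of $\phi(A)$ takes each value with probability at most $\rho$. Then
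$$H(U)\ge\log(1/\rho)-k\big(I(U;A)+I(V;A)\big).$$

*Proof.* Let $U_0$ have the law of $U$. For $j=1,\dots,k$, perform two steps with fresh randomness.

1. Draw $A_j$ from the law of $A$ given $U=U_{j-1}$, and put $V_j=U_{j-1}+\phi(A_j)$.
2. Draw $A'_j$ from the law of $A$ given $V=V_j$, and put $U_j=V_j-\phi(A'_j)$.

Inductively, $(U_{j-1},A_j)$ has the law of $(U,A)$, the pair $(V_j,A_j')$ has the law of $(V,A)$, and $U_j$ has the law of $U$.

Let $P$ be the law of $(U_0,A_1,A_1',\dots,A_k,A_k')$, and let $P^*$ be the product of its marginals. By the chain rule, the relative entropy is
$$D(P\|P^*)=k\big(I(U;A)+I(V;A)\big).$$
Under $P^*$, the function $U_k=U_0+\sum\phi(A_j)-\sum\phi(A_j')$ takes each value with probability at most $\rho$. The data processing inequality now gives $D(P\|P^*)\ge\log(1/\rho)-H(U)$. ∎

From here to the end of Section 4, assume that $Q,b_1,\dots,b_r$ are independent. For $\lambda\in\Lambda$ and $n\ge0$, let $m_i(n)$ be the largest integer $m$ with $\lambda_ib_i^m\le Q^n$. Put
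$$\lambda_i(n)=\lambda_ib_i^{m_i(n)}Q^{-n}.$$
Then $m_i(0)=0$, $\lambda(n)\in\Lambda$, and
$$Q^M/b_i<b_i^{m_i(n+M)-m_i(n)}<b_iQ^M.\tag{3}$$

Put $\kappa=r(r+3)$. For an integer $Y\ge2$, call $\lambda$ *$Y$-Diophantine* if $\|\xi\cdot\lambda\|>Y^{-r(r+2)}$ for all $\xi\in\mathbb Z^r$ with $0<|\xi|_\infty\le Y$.

**Lemma 7.** (a) Let $\lambda$ be $Y$-Diophantine. Among any $Y^\kappa$ consecutive integers $A$, only $O_r(Y^{\kappa-r})$ put $\lambda A$ in a given cube of side $1/Y$ in $\mathbb T^r$.

(b) There is $C$, independent of $Y$, such that
$$\limsup_{T\to\infty}\ \sup_{\lambda\in\Lambda}\frac1T\#\{0\le n<T:\lambda(n)\text{ is not }Y\text{-Diophantine}\}\le C/Y.$$

*Proof.* (a) Majorise the indicator of the cube by $O_r(Y^{-r})$ times a translated product of Fejér kernels of order $Y$. The count is then at most a constant times
$$Y^{-r}\sum_{|\xi|_\infty<Y}\Big|\sum_Ae^{2\pi iA\,\xi\cdot\lambda}\Big|\le Y^{-r}\big(Y^\kappa+(2Y)^rY^{r(r+2)}\big)=O_r(Y^{\kappa-r}).$$

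(b) Identify $\Lambda$ with $\mathbb T^r$ by $\lambda_i=b_i^{-\theta_i}$, $0\le\theta_i<1$. Then $\lambda(n)$ corresponds to $\theta+n\omega$, where $\omega_i=\log Q/\log b_i$. Let $\mathcal G$ be the closure of $\mathbb Z\omega$. Its tangent space $\mathfrak g\subset\mathbb R^r$ is spanned by rational vectors.

Since $\omega_i$ is irrational, $\mathfrak g$ contains a rational vector $w$ with $w_i\ne0$. For this vector, independence gives $w_i\log b_i\ne w_j\log b_j$ for all $j\ne i$. A real vector space is not a finite union of proper subspaces. So we can fix $w\in\mathfrak g$ with $|w|_\infty\le1$ such that the numbers $u_i=w_i\log b_i$ are distinct and nonzero.

Let $F\subset\mathbb T^r$ consist of the points that are not $Y$-Diophantine, together with those that have a zero coordinate. This set is closed.

Fix $\theta$. The segment $\theta+\tau w$, $0\le\tau\le1$, splits into at most $r+1$ pieces, in the interior of which $\lambda_i=c_ie^{-u_i\tau}$ with constants $c_i\ge b_i^{-2}$. The functions $1,e^{-u_1\tau},\dots,e^{-u_r\tau}$ are linearly independent. Hence, for $\xi_0\in\mathbb Z$ and $\xi\in\mathbb Z^r\setminus\{0\}$, the function
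$$f(\tau)=\xi_0+\sum_i\xi_ic_ie^{-u_i\tau}$$
has $\sup_{[0,1]}|f|$ bounded below by a positive constant. By Turán–Nazarov, the set where $|f|\le Y^{-r(r+2)}$ has measure $O(Y^{-r-2})$. Only $O(Y^{r+1})$ pairs $(\xi_0,\xi)$ are relevant. Therefore
$$|\{\tau\in[0,1]:\theta+\tau w\in F\}|\le C/Y\quad\text{for every }\theta.$$

Let $\nu$ be a weak limit of the uniform measures on orbit segments $(\theta+n\omega)_{n<T}$, with $T\to\infty$ and $\theta$ allowed to vary. Then $\nu$ is invariant under translation by $\omega$, hence by $\mathcal G$. Fubini's theorem gives $\nu(F)\le C/Y$. Since $F$ is closed, (b) follows. ∎

## 4. An entropy inequality

Fix $\lambda\in\Lambda$ and $t\in\mathbb T^r$. Given base-$Q$ digits $a_1,a_2,\dots$, put $x_n=\sum_{j\le n}a_jQ^{-j}$. Define the *state* at time $n$ by
$$z_n=\big(b_i^{m_i(n)}(t_i+\lambda_ix_n)\big)_{i\le r}\in\mathbb T^r.$$
If the expansion of $x$ begins with $a_1,\dots,a_{n+1}$, then
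$$\big(b_i^{m_i(n)}(t_i+\lambda_ix)\big)_{i\le r}\quad\text{is within }1/Q\text{ of}\quad z_n+\lambda(n)a_{n+1}/Q.\tag{4}$$

Let $Z_{n,M}$ be $z_n$ rounded down, coordinate by coordinate, to the finite group
$$\Gamma_{n,M}=\prod_i\big(b_i^{-(m_i(n+M)-m_i(n))}\mathbb Z\big)/\mathbb Z.$$
Write $Z_n=Z_{n,1}$. By (3), $Z_n$ records the state to precision about $1/Q$.

**Proposition 8.** There is $T_0=T_0(Q,b_1,\dots,b_r)$ with the following property. Let $T\ge T_0$, $\lambda\in\Lambda$ and $t\in\mathbb T^r$. Let $a_1,\dots,a_T$ be random digits, and let $\eta$ be the proportion of levels that are not spread. Then
$$\frac1T\sum_{n=0}^{T-1}H(Z_n,a_{n+1})\ \ge\ \frac1TH(a_1,\dots,a_T)+(r-\kappa\eta)\log Q-r.\tag{5}$$

*Proof.* Suppose that (5) fails along a sequence of examples with $T\to\infty$. Extend each digit string by zeros. Write $\langle g_n\rangle$ for the limit of $\frac1T\sum_{n<T}g_n$ along the sequence. Only countably many bounded quantities $g_n$ occur below, so after passing to a subsequence all these limits exist. Shifting $n$ by a fixed amount does not change them. We may also assume that $\eta\to\bar\eta$ and $\frac1TH(a_1,\dots,a_T)\to\bar h$.

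Put $A_{n,M}=\sum_{j=1}^Ma_{n+j}Q^{M-j}$, and define
$$E(M)=\langle H(Z_{n,M})\rangle,\qquad F(M)=\langle H(A_{n,M}\mid Z_{n,M})\rangle,\qquad J(M)=E(M)+F(M).$$
The failure of (5) gives
$$J(1)\le\bar h+(r-\kappa\bar\eta)\log Q-r.\tag{6}$$
Since $Z_{n,M}$ is a function of $a_1,\dots,a_n$, we also have
$$F(M)\ge\langle H(A_{n,M}\mid a_1,\dots,a_n)\rangle=M\bar h.\tag{7}$$

*Step 1: subadditivity.* Given $n,N,M$, abbreviate
$$Z=Z_{n,N},\qquad A=A_{n,N},\qquad Z'=Z_{n+N,M},\qquad A'=A_{n+N,M}.$$
By the definition of the states,
$$z_{n+N}=\big(b_i^{m_i(n+N)-m_i(n)}z_{n,i}\big)_i+\lambda(n+N)A.$$
Round the two terms on the right down to $\Gamma_{n+N,M}$, and call the results $U$ and $\phi(A)$. Put $V=U+\phi(A)$.

The variable $U$ lists the digits of $z_n$ that follow those in $Z$. So $(Z,U)$ carries the same information as $Z_{n,N+M}$. Also, $V$ and $Z'$ differ by a carry of $0$ or $1$ in the last place of each coordinate. Each therefore determines the other up to $2^r$ possibilities. With $c=r\log2$, this gives
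$$H(U,A'\mid Z,A)=H(V,A'\mid Z,A)\le H(Z',A')+c$$
and
$$H(A'\mid Z,A,U)\le H(A'\mid Z')+c.\tag{8}$$
By the chain rule, $J(N+M)\le J(N)+J(M)+c$ and $F(N+M)\le F(N)+F(M)+c$.

By Fekete's lemma, $J(M)/M$, $F(M)/M$ and $E(M)/M$ have limits $\bar J$, $\bar F$ and $\bar E=\bar J-\bar F$. The same lemma and (7) give
$$J(1)+c\ge\bar J\ge\bar E+\bar h.\tag{9}$$

*Step 2: approximate independence.* Take $N=\kappa M$ and let $M\to\infty$. We have
$$\langle H(U\mid Z)\rangle=E(N+M)-E(N)=\bar EM+o(M),$$
$$\langle H(V\mid Z)\rangle\le E(M)+c=\bar EM+o(M).$$
The chain rule and (8) give
$$\langle H(V\mid Z,A)\rangle=\langle H(U\mid Z,A)\rangle\ge J(N+M)-J(N)-F(M)-c=\bar EM+o(M).$$
Therefore
$$\langle I(U;A\mid Z)+I(V;A\mid Z)\rangle=o(M).\tag{10}$$

*Step 3: a lower bound for $\bar E$.* Fix $\varepsilon\in(0,1)$ and take $k$ from Lemma 5. Implied constants in this step may depend on $k$, $Q$ and the bases, but not on $n$ or $M$.

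Let $B_n$ be the number of levels in $(n,n+N]$ that are not spread. Then $\langle B_n\rangle=\bar\eta N$. Condition on a value of $Z$. Since $Z$ is a function of $a_1,\dots,a_n$, the other $N-B_n$ levels remain spread for the conditioned string $a_{n+1},\dots,a_{n+N}$.

Let $A_1,\dots,A_k$ be independent copies of $A$ under this conditional law. By Lemma 5, their sum $S\in[0,kQ^N)$ takes each value with probability at most $Q^{-N+\varepsilon N+B_n}$.

Suppose that $\lambda(n+N)$ is $Q^M$-Diophantine. By (3), prescribing $\sum_j\phi(A_j)$ confines $\lambda(n+N)S$ to $O(1)$ cubes of side $Q^{-M}$. By Lemma 7(a), this leaves $O(Q^{N-rM})$ values of $S$. So $\sum_j\phi(A_j)$ takes each value with probability $O(Q^{-rM+\varepsilon N+B_n})$. Apply Lemma 6 and average over the values of $Z$:
$$H(U\mid Z)\ge(rM-\varepsilon N-B_n)\log Q-O(1)-k\big(I(U;A\mid Z)+I(V;A\mid Z)\big).$$

For the remaining $n$, this inequality holds trivially after subtracting $rM\log Q$ from the right side. By Lemma 7(b), those $n$ have limiting proportion $O(Q^{-M})$.

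Average over $n$, divide by $M$, and let $M\to\infty$ using (10). We obtain $\bar E\ge(r-\kappa\varepsilon-\kappa\bar\eta)\log Q$. Letting $\varepsilon\to0$ and using (9) gives
$$J(1)\ge\bar h+(r-\kappa\bar\eta)\log Q-r\log2.$$
This contradicts (6). ∎

## 5. An upper bound

The next proposition is the intersection theorem of [Sh, Wu, CS], stated for neighbourhoods of the sets. We do not claim it as new. We need this exact form, and it follows quickly from Proposition 8.

**Proposition 9.** Let $b_1,\dots,b_r$ be independent. Let $K_i\subset\mathbb T$ be nonempty and closed, with $b_iK_i\subset K_i$ and box dimension $d_i$. Put $K=\prod K_i$ and $s=1-\sum(1-d_i)$. For integers $R\ge1$ let
$$\Phi(R)=\max_{\lambda\in\Lambda,\ t\in\mathbb T^r}\#\{0\le a<R:\operatorname{dist}(t+\lambda a/R,K)\le1/R\}.$$
Then $\Phi(R)\le R^{\max(s,0)+o(1)}$.

*Proof.* If the distance $1/R$ is replaced by $\rho/R$, the count is at most $\lceil\rho\rceil^r\Phi(R)$. To see this, cover a cube of radius $\rho/R$ by cubes of radius $1/R$, and translate $t$.

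Let $\sigma=\limsup\log\Phi(R)/\log R$. We may assume that $\sigma>0$. Fix $0<\varepsilon<\sigma/4$, and let $Q$ be a sufficiently large prime.

For $Q^{T-1}<R\le Q^T$, the injection $a\mapsto\lfloor aQ^T/R\rfloor$ shows that $\Phi(R)\le(Q+1)^r\Phi(Q^T)$. So for arbitrarily large $T$ there are $\lambda$, $t$ and a set $\mathcal S$ of at least $Q^{(\sigma-\varepsilon)T}$ digit strings of length $T$ with $\operatorname{dist}(t+\lambda x_T,K)\le Q^{-T}$.

By invariance and (4), these strings satisfy
$$\operatorname{dist}\big(z_n+\lambda(n)a_{n+1}/Q,\,K\big)\le(1+\max_ib_i)/Q\qquad(0\le n<T).$$
For large $Q$ this has two consequences.

1. In the tree of prefixes of $\mathcal S$, every vertex has at most $O(\Phi(Q))\le Q^{\sigma+\varepsilon}$ children.
2. For each $n$, the pair $(Z_n,a_{n+1})$ takes at most $Q^{1+\sum d_i+\varepsilon}=Q^{r+s+\varepsilon}$ values. Indeed, once $a_{n+1}$ is given, $z_n$ lies within $O(1/Q)$ of a fixed translate of $K$.

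We prune the tree from the leaves upwards, so that all vertices at depth $n$ have the same number $k_n$ of children. Let $N_j$ be the number of vertices at depth $n$ with at least $j$ surviving children. Choose $k_n$ to be a value of $j$ that maximises $jN_j$. Keep those $N_{k_n}$ vertices, each with exactly $k_n$ children. Since $\sum_{j\le Q}N_j\le(1+\log Q)\max_jjN_j$, this retains a proportion at least $1/(1+\log Q)$ of the leaves. Hence $\prod k_n\ge Q^{(\sigma-2\varepsilon)T}$.

Choose a surviving string uniformly at random. Level $n+1$ is spread exactly when $k_n\ge4$. By consequence 1, the proportion $\eta$ of other levels satisfies
$$Q^{\sigma-2\varepsilon}\le3Q^{(\sigma+\varepsilon)(1-\eta)}.$$
So $\eta\le4\varepsilon/\sigma$ for large $Q$. Proposition 8 and consequence 2 now give
$$r+s+\varepsilon\ge\sigma-2\varepsilon+r-4\kappa\varepsilon/\sigma-r/\log Q.$$
Letting $Q\to\infty$ and then $\varepsilon\to0$ gives $\sigma\le s$. ∎

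## 6. Sparse corrections

A *$u$-sparse correction* of length $m$ in base $b$ is a number $\sum_{j=1}^mc_jb^{-j}$, where the $c_j$ are integers with $|c_j|<b$ and at most $u$ of them are nonzero.

**Lemma 10.** If $y'-y$ is within $Cb^{-m}$ of a $u$-sparse correction modulo $1$, then
$$W(\mathcal E^b_m(y),\mathcal E^b_m(y'))\le(u+C)/m.$$

*Proof.* The left side is at most $\frac1m\sum_{l<m}\|b^l(y'-y)\|$. A nonzero $c_j$ contributes at most $\sum_{l<j}(b-1)b^{l-j}\le1$ to the sum. The error term contributes at most $C$. ∎

**Corollary 11.** For every $\delta>0$ there is $\varepsilon>0$, depending only on $\delta$ and the bases, such that the following holds in the setting of Proposition 9. Let $R$ be large, $\lambda\in\Lambda$ and $t\in\mathbb T^r$. Consider the $x\in[0,1)$ such that, for each $i$, the first $\ell_i(R)$ base-$b_i$ digits of $t_i+\lambda_ix$ differ in at most $\varepsilon\ell_i(R)$ places from an expansion of some point of $K_i$. These $x$ meet at most $R^{\max(s,0)+\delta}$ of the intervals $[a/R,(a+1)/R)$.

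*Proof.* For such an $a$, the point $t+\lambda a/R$ lies within $2/R$ of $K+e$, where each $e_i$ is an $\varepsilon\ell_i(R)$-sparse correction of length $\ell_i(R)$. The number of vectors $e$ is at most
$$\prod_i\ \sum_{j\le\varepsilon\ell_i(R)}\binom{\ell_i(R)}{j}(2b_i)^j,$$
which is at most $R^{\delta/2}$ for small $\varepsilon$. Each $e$ accounts for at most $2^r\Phi(R)$ values of $a$. ∎

**Lemma 12.** Let $\mu$ be an ergodic $\times b$-invariant probability measure. Let $d=h(\mu)/\log b$ and $\varepsilon\in(0,1)$.

(a) There is a nonempty closed invariant set $K$, of box dimension at least $d-\varepsilon$, such that $\sup_{y\in K}W(\mathcal E_m^b(y),\mu)\le\varepsilon$ for all large $m$.

(b) There is a nonempty closed invariant set $K$, of box dimension at most $d+\varepsilon$, with the following property. If $x$ is generic for $\mu$, then for all large $m$ the first $m$ digits of $x$ differ in at most $2\varepsilon m$ places from an expansion of some point of $K$.

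*Proof.* Identify words of length $L$ with $b$-adic intervals of length $b^{-L}$. For a nonempty set $\mathcal B$ of such words, let $K(\mathcal B)$ consist of the points with an expansion that is a shift of an infinite concatenation of words of $\mathcal B$. This set is closed and invariant, and its box dimension is $\log|\mathcal B|/(L\log b)$. We take $L$ large.

(a) By the ergodic theorem, the set of $y$ with $W(\mathcal E_L^b(y),\mu)\le\varepsilon/2$ has measure at least $1/2$. Let $\mathcal B$ consist of the intervals that meet it. The Shannon–McMillan theorem gives $|\mathcal B|\ge b^{(d-\varepsilon)L}$. By Lemma 10 and convexity, every $y\in K(\mathcal B)$ satisfies
$$W(\mathcal E_m^b(y),\mu)\le\varepsilon/2+1/L+2L/m.$$

(b) By the Shannon–McMillan theorem, some family of at most $b^{(d+\varepsilon)L}/3$ intervals has total measure greater than $1-\varepsilon$. Add both neighbours of each interval to form $\mathcal B$. The interior $O$ of the union of $\mathcal B$ then has $\mu(O)>1-\varepsilon$.

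If $x$ is generic and $m$ is large, at most $\varepsilon m$ indices $j<m$ have $b^jx\notin O$. Some residue class modulo $L$ contains at most $\varepsilon m/L$ of them. Cut the expansion of $x$ into words of length $L$ along this class. Replace the words that are not in $\mathcal B$, and the initial incomplete word. This produces a point of $K(\mathcal B)$, and changes at most $\varepsilon m+L$ of the first $m$ digits. ∎

We can now prove the conclusion of Theorem 4 for most translations.

**Lemma 13.** In the setting of Theorem 4, let $0<\varepsilon<s$ and $\beta>0$. For every sufficiently large power $Q$ of $b_0$ and every $\lambda\in\Lambda$, the inequality
$$\#\{a\in\mathcal D(Q):\Delta_Q(t+\lambda a/Q)\le\varepsilon\}\ge Q^{s-\varepsilon}\tag{11}$$
holds for all $t\in\mathbb T^r$ outside a set of Lebesgue measure at most $\beta$.

*Proof.* By Lemma 12(a), choose closed invariant sets $K_1,\dots,K_r$, of box dimensions $d_i'$, such that $\Delta_Q\le\varepsilon/2$ on $K=\prod_{i=1}^rK_i$ for large $Q$, and
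$$s':=d_0-\sum_{i=1}^r(1-d_i')>s-\varepsilon>0.$$
Put
$$g(t)=\#\{a\in\mathcal D(Q):\operatorname{dist}(t+\lambda a/Q,K)\le1/Q\}.$$
All estimates below are uniform in $\lambda$.

The mean of $g$ is $Q^{d_0}$ times the volume of the $1/Q$-neighbourhood of $K$, so it equals $Q^{s'+o(1)}$.

For $a\in\mathcal D(Q)$, the point $a/Q$ lies within $1/Q$ of the base-$b_0$ Cantor set with digit set $D_0$. Apply Proposition 9 to the $r+1$ bases $b_0,\dots,b_r$, with $\lambda_0=1$ and $t_0=0$. It gives $\max g\le Q^{s'+o(1)}$. Comparing the mean with the maximum, we see that
$$\Omega=\{t:g(t)\ge Q^{s-\varepsilon}\}$$
has measure at least $Q^{-o(1)}$.

Attach to $t$ the string formed by the first $\ell_i(Q)$ digits of each $t_i$. For uniform $t$, this string consists of $\ell=\sum_i\ell_i(Q)\asymp\log Q$ independent digits. Let $f(t)$ be its Hamming distance from the set of strings of points of $\Omega$. McDiarmid's inequality gives
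$$Q^{-o(1)}\le\mathbb P(f=0)\le\exp\big(-2(\mathbb Ef)^2/\ell\big).$$
Thus $\mathbb Ef=o(\ell)$. By Markov's inequality, $f(t)\le\mathbb Ef/\beta=o(\ell)$ outside a set of measure at most $\beta$.

For $t$ outside that set, choose $t'\in\Omega$ whose string is at distance $f(t)$. Let $a$ be counted by $g(t')$. Then $t+\lambda a/Q$ differs from a point of $K$, in each coordinate, by an $o(\ell)$-sparse correction plus $O(1/Q)$. Lemma 10 gives $\Delta_Q(t+\lambda a/Q)\le\varepsilon/2+o(1)$. This proves (11). ∎

## 7. Proof of Theorem 4

Fix $0<\varepsilon<s$. First choose $\beta\in(0,1)$ so small that
$$\frac{r+\log(2b_1\cdots b_r)}{\log(1/\beta)}\le\frac\varepsilon2.$$
Then fix a large power $Q$ of $b_0$ for which Lemma 13 applies and $Q^{s-\varepsilon}\ge4$. Let $R$ be a much larger power of $b_0$, and define $T$ by $Q^T\le R<Q^{T+1}$. Fix any $\lambda$ and $t$, and use the notation of Section 4.

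**The random construction.** The elements of $\Gamma_{n,1}$ index congruent boxes that partition $\mathbb T^r$. Call a box *good at time $n$* if it contains a point $t^*$ such that (11) holds for the pair $(t^*,\lambda(n))$. By Lemma 13, the other boxes, which we call *bad*, form a proportion at most $\beta$.

For each good box, fix such a point $t^*$, and let the *options* of the box be the digits counted in (11). For a bad box, let the options be all of $\mathcal D(Q)$. Since $d_0\ge s$, every box has at least $Q^{s-\varepsilon}$ options.

Given $a_1,\dots,a_n$, choose $a_{n+1}$ uniformly among the options of the box $Z_n$. Every level is then spread.

**Bad boxes are rarely visited.** The conditional law of $a_{n+1}$ given the past depends only on $Z_n$. Hence
$$H(a_1,\dots,a_T)=\sum_{n<T}H(a_{n+1}\mid Z_n).$$
Proposition 8 with $\eta=0$ therefore gives
$$\frac1T\sum_{n<T}H(Z_n)\ge r\log Q-r.$$
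Let $\pi_n$ be the probability that $Z_n$ is bad. Conditioning on whether $Z_n$ is bad, and using (3), we get
$$H(Z_n)\le\log2+\log(b_1\cdots b_rQ^r)-\pi_n\log(1/\beta).$$
By the choice of $\beta$, it follows that $\frac1T\sum_{n<T}\pi_n\le\varepsilon/2$.

So with probability at least $1/2$ there are at most $\varepsilon T$ bad steps. Each string has probability at most $Q^{-(s-\varepsilon)T}$. Hence at least $\frac12Q^{(s-\varepsilon)T}\ge R^{s-2\varepsilon}$ strings have at most $\varepsilon T$ bad steps.

**These strings have the required statistics.** Take such a string, and append copies of a fixed digit of $D_0$ to obtain $x=a/R$ with $a\in\mathcal D(R)$. Distinct strings give distinct $a$.

Split the $\times b_i$-orbit of $t_i+\lambda_ix$ into the time segments $[m_i(n),m_i(n+1))$, for $n<T$. Each has length $\ell_i(Q)+O(1)$, and their total length is $\ell_i(R)+O_Q(1)$.

If step $n$ is good, then by (3) and (4) the $n$th segment starts within $O(1/Q)$ of $t_i^*+\lambda_i(n)a_{n+1}/Q$. By Lemma 10, its empirical measure is within $\varepsilon+O(1/\log Q)\le2\varepsilon$ of $\mu_i$. The implied constants here depend only on the bases.

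The bad segments make up a proportion at most $2\varepsilon$ of the total length, and $W\le1/2$. By convexity, $\Delta_R(t+\lambda a/R)\le4\varepsilon$ for large $R$. None of the thresholds depends on $\lambda$ or $t$. Replacing $\varepsilon$ by $\varepsilon/4$ proves the theorem. ∎

## 8. Proofs of Theorems 1–3

### Theorems 1 and 2

For Theorem 1, take $b_i=p_i$ and $D_i=\{0,\dots,(p_i-1)/2\}$. The two definitions of $s$ then agree. Legendre's formula gives
$$v_p\binom{2n}{n}=\#\{j\ge1:\{n/p^j\}\ge1/2\}.\tag{12}$$
This is zero if all base-$p$ digits of $n$ are less than $p/2$. It is always at least the number of digits greater than $p/2$.

**Lower bounds.** Since $s>0$, each $D_i$ has at least two elements. For $i\ge1$ and $0\le\gamma<1$, let $\mu_{i,\gamma}$ be the Bernoulli measure in base $b_i$ whose digit law is
$$(1-\gamma)\,\mathrm{Unif}(D_i)+\gamma\,\mathrm{Unif}\{0,\dots,b_i-1\}.$$
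Let $s_\gamma$ be the corresponding exponent in Theorem 4. By concavity of entropy, $s_\gamma>s$ when $\gamma>0$.

Define closed sets $F_i\subset\mathbb T$ as follows. For Theorem 1, let $F_i=[1/2,1]$. For Theorem 2, let $F_i=\bigcup_{d\notin D_i}[d/b_i,(d+1)/b_i]$. In both cases $F_i$ meets the support of the non-atomic measure $\mu_{i,0}$ in a finite set, so $\mu_{i,0}(F_i)=0$. Hence there is $\rho>0$ such that
$$W(\nu,\mu_{i,0})\le2\rho\quad\Longrightarrow\quad\nu(F_i)\le\varepsilon s/2.$$
Fix $\gamma>0$ with $W(\mu_{i,\gamma},\mu_{i,0})\le\rho$ for all $i$.

Let $R$ be the largest power of $b_0$ not exceeding $X$. Apply Theorem 4 to the measures $\mu_{i,\gamma}$, with accuracy smaller than both $\rho$ and $s_\gamma-s$. Take $t=0$ and $\lambda_i=Rb_i^{-\ell_i(R)}$. The first $\ell_i(R)$ points of the orbit of $\lambda_in/R$ are then the numbers $n/b_i^j$, for $1\le j\le\ell_i(R)$.

For large $X$ we obtain at least $3X^s$ integers $n\in\mathcal D(R)$ such that, for all $i\ge1$,
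$$\#\{1\le j\le\ell_i(R):n/b_i^j\in F_i\}\le\tfrac12\varepsilon s\,\ell_i(R)\le\varepsilon s\log X.$$
At least $X^s$ of these integers exceed $X^s$, and for them the right side is at most $\varepsilon\log n$.

In Theorem 2, the left side bounds the number of digits outside $D_i$. In Theorem 1 it bounds the valuation (12), because $n/p_i^j<1/2$ for $j>\ell_i(R)$. The condition in base $b_0$ holds because $n\in\mathcal D(R)$.

**Upper bounds.** By the remark after (12), it suffices to treat Theorem 2. An integer $n=R+a\in[R,2R)$ has at least $\ell_i(R)$ digits in base $b_i$. Its lowest $\ell_i(R)$ digits are the first digits of $t_i+\lambda_ia/R$ modulo $1$, where $t_i=\lambda_i=Rb_i^{-\ell_i(R)}$.

Apply Corollary 11 to the bases $b_0,\dots,b_r$ and the Cantor sets with digit sets $D_i$. For small $\varepsilon$ and large $R$, at most $R^{s+\delta/2}$ integers in $[R,2R)$ qualify. Summing over the powers of two $R\le X$ completes the proof. ∎

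### Theorem 3

Let $G$ be the set in question, and put $s=1-\sum_i(1-d_i)$.

**Upper bound.** It suffices to treat a finite list of $r$ bases, since an infinite list can be truncated. Given $\delta>0$, choose $\varepsilon\in(0,\delta)$ so small that Corollary 11 holds with $2\varepsilon$. Take the sets $K_i$ from Lemma 12(b).

Let $G_{m_0}$ be the set of $x\in G$ for which the conclusion of Lemma 12(b) holds in every base for all $m\ge m_0$. Then $G=\bigcup_{m_0}G_{m_0}$. By Corollary 11 with $\lambda=(1,\dots,1)$ and $t=0$, each $G_{m_0}$ has upper box dimension at most $\max(s,0)+(r+1)\delta$. Hence
$$\dim_HG\le\dim_PG\le\max(s,0).$$

**Lower bound.** Assume that $s>0$. For each $l\ge1$, apply Theorem 4 with accuracy $1/l$ to the first $l$ bases, or to all of them if there are fewer. Take for $b_0$ a prime dividing none of these bases, with the full digit set. Fix a value $R^{(l)}\ge2^l$ for which the conclusion holds.

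Choose $l(j)\to\infty$ so slowly that $R_j=R^{(l(j))}$ satisfies $\log R_j=o(j)$. Put $P_0=1$ and $P_j=R_1\cdots R_j$. Then $\log P_{j+1}/\log P_j\to1$.

We construct a random point $x=\sum_ja_j/P_j$, with $0\le a_j<R_j$. Suppose that the partial sum $x_{j-1}$ has been chosen. Put
$$m_{i,j}=\lfloor\log_{b_i}P_{j-1}\rfloor,\qquad\lambda_i=b_i^{m_{i,j}}/P_{j-1},\qquad t_i=b_i^{m_{i,j}}x_{j-1}.$$
Theorem 4 supplies at least $R_j^{s-1/l(j)}$ values $a_j$ for which $\Delta_{R_j}(t+\lambda a_j/R_j)\le1/l(j)$ in the first $l(j)$ bases. Choose one of them uniformly.

Fix $i$. Whatever the later choices are, $b_i^{m_{i,j}}x$ lies within $1/R_j$ of $t_i+\lambda_ia_j/R_j$. By Lemma 10, the empirical measure of the orbit of $x$ over the times $[m_{i,j},m_{i,j+1})$ tends to $\mu_i$ as $j\to\infty$. Since $m_{i,j+1}/m_{i,j}\to1$, the point $x$ is generic for $\mu_i$. So $x\in G$.

Each initial string $(a_1,\dots,a_j)$ has probability at most $P_j^{-s+o(1)}$. An interval of length $\rho\in(1/P_{j+1},1/P_j]$ is compatible with at most three such strings. It therefore has probability at most $\rho^{s-o(1)}$. The mass distribution principle gives $\dim_HG\ge s$. ∎
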